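# Nuclear $\mathcal Z$-stable C\*-algebras have nuclear dimension at most one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\dim_{\rm nuc}(A\otimes\mathcal Z)\le1$ for every nuclear C\*-algebra $A$, with no assumption on ideals, traces or K-theory. For separable nuclear $A$, the decomposition rank of $A\otimes\mathcal Z$ is $0$, $1$ or $\infty$. It is finite exactly when all lower semicontinuous traces on all quotients of the unitization of $A$ are quasidiagonal. In particular, $\operatorname{dr}(C(X)\otimes\mathcal Z)=1$ for every nonempty compact Hausdorff space $X$.

## 1. Introduction

Let $\mathcal Z$ be the Jiang–Su algebra. Tikuisis [T] showed that $C(D^n)\otimes\mathcal Z$ cannot be locally approximated by subhomogeneous algebras of dimension less than $n$. So dimension reduction by subhomogeneous models fails for non-simple algebras. The non-simple Toms–Winter problem asks whether $\mathcal Z$-stability nevertheless forces a nuclear C\*-algebra to have finite nuclear dimension; see [TW], [RT] and [STW, Section 23].

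The best previous results are the following, for separable nuclear $A$.

- If $A$ is simple, then $\dim_{\rm nuc}(A\otimes\mathcal Z)\le 1$, and finiteness of the decomposition rank is governed by stable finiteness and quasidiagonality of traces. This is due to Castillejos, Evington, Tikuisis, White and Winter [CETWW] and to Castillejos and Evington [CE]. The simple Toms–Winter conjecture was recently completed in [EHSSTW], together with work of Thiel.
- If $A$ is $\mathcal O_\infty$-stable, then $\dim_{\rm nuc}A\le1$, by Bosa, Gabe, Sims and White [BGSW].
- If $A$ is locally subhomogeneous, then $\operatorname{dr}(A\otimes\mathcal Z)\le2$, by Tikuisis and Winter [TW] and Elliott, Niu, Santiago and Tikuisis [ENST]. The expected bound is $1$ [STW].

There are also bounds for special extensions and for graph algebras; see [EFS]. To my knowledge, even finiteness of $\dim_{\rm nuc}(A\otimes\mathcal Z)$ was open in general.

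**Theorem A.** *For every nuclear C\*-algebra $A$, we have $\dim_{\rm nuc}(A\otimes\mathcal Z)\le1$.*

Thus a separable nuclear $\mathcal Z$-stable C\*-algebra has nuclear dimension $0$ if it is AF, and $1$ otherwise.

To treat decomposition rank we need unbounded traces. A *trace* will mean a lower semicontinuous tracial weight $A_+\to[0,\infty]$, not necessarily densely finite. Fix a free ultrafilter $\omega$. Traces $\tau_n$ on C\*-algebras $E_n$ induce a trace on the norm ultraproduct $\prod_\omega E_n$, by [ERS, Lemma 3.1]:
$$\tau_\omega(x)=\sup_{\kappa>0}\lim_{n\to\omega}\tau_n((x_n-\kappa)_+).$$

**Definition.** A trace $\tau$ on a separable nuclear C\*-algebra $A$ is *quasidiagonal* if $\tau=\tau_\omega\circ\Psi$ for a \*-homomorphism $\Psi:A\to\prod_\omega F_n$, where the $F_n$ are finite-dimensional and carry finite traces $\tau_n$.

For tracial states this is the usual notion, by the Choi–Effros lifting theorem. Let $\tilde A$ denote the minimal unitization of $A$.

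**Theorem B.** *For a separable nuclear C\*-algebra $A$, the following are equivalent.*

1. $\operatorname{dr}(A\otimes\mathcal Z)\le1$.
2. $\operatorname{dr}(A\otimes\mathcal Z)<\infty$.
3. *Every trace on every quotient of $\tilde A$ is quasidiagonal.*

**Corollary C.** *If $A$ is locally approximated by separable subalgebras of finite decomposition rank, for example if $A$ is locally subhomogeneous, then $\operatorname{dr}(A\otimes\mathcal Z)\le1$. For every nonempty compact Hausdorff space $X$,*
$$\operatorname{dr}(C(X)\otimes\mathcal Z)=\dim_{\rm nuc}(C(X)\otimes\mathcal Z)=1.$$

Example 6.2 shows that the unbounded traces in Theorem B are needed. We do not address the converse problem, of deducing $\mathcal Z$-stability from finite nuclear dimension [RT].

### Method

We measure approximate intertwining relations in row and column norms. This gives a convex condition, which can be checked in one factor representation at a time (Section 2). Free circular elements turn these estimates into operator norm estimates, and a sorting argument then produces an order zero approximation of $a\mapsto a\otimes h$ (Section 3). In a factor, the convex condition follows from quasidiagonality of the trace (Section 4). For cones, the required quasidiagonality is automatic (Section 5).

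Several ingredients have precedents. The two colours $h$ and $1-h$ come from [SWW, BBSTWW]. Convexity in the bidual is used for decomposable approximations in [HKW, BCW]. Quasidiagonality of bounded traces on cones appears in [SWW, BCW]. The use of random matrices to obtain comparison from row and column estimates is due to Haagerup and Thorbjørnsen [HT1].

### Standard facts

We use the usual abbreviations cp, cpc and ucp. Basic results on nuclearity and quasidiagonality can be found in [BO].

A \*-homomorphism has nuclear dimension at most $d$ if it is a point-norm limit of maps $\varphi\psi$ through finite-dimensional algebras $F^{(0)}\oplus\dots\oplus F^{(d)}$, with $\psi$ cpc and each $\varphi|_{F^{(l)}}$ cpc order zero. Decomposition rank also requires $\varphi$ to be contractive. The dimensions of an algebra are those of its identity map. Upper bounds for both pass to ideals, quotients, unitizations and local approximations [KW, WZ2].

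**(F1)** If $A$ is separable and $\mathcal Z$-stable, both dimensions of $A$ equal those of the first factor embedding $A\to A\otimes\mathcal Z$ [TW, Proposition 2.6].

**(F2)** Cpc order zero maps on $A$ correspond to \*-homomorphisms on $C_0(0,1]\otimes A$. They have a functional calculus, are closed under tensor products, and pull traces back to traces [WZ1]. When $A$ is finite-dimensional they lift along quotient maps [KW].

**(F3)** The algebra $\mathcal Z\cong\mathcal Z\otimes\mathcal Z$ has decomposition rank one, stable rank one, strict comparison and a unique tracial state $\tau_{\mathcal Z}$. It contains a positive contraction whose distribution is Lebesgue measure on $[0,1]$. For every $N$ there are cpc order zero maps $\iota:M_N\to\mathcal Z$ with $\tau_{\mathcal Z}(\iota(1))$ arbitrarily close to $1$. See [R, RW].

**(F4)** Call a sequence of positive contractions $y_n\in\mathcal Z$ a *Lebesgue sequence* if its distributions converge weakly to Lebesgue measure. For such a sequence there are unitaries $u_n\in\mathcal Z$ with
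$$\|y_n+u_ny_nu_n^*-1\|\to0.$$
Indeed, put $y_n'=1-y_n$ and fix $r>0$. The distribution functions converge uniformly. So for large $n$, strict comparison gives $(y_n-t-r)_+\precsim(y_n'-t)_+$ for all $t\ge0$, and symmetrically. In stable rank one, these inequalities bound the distance between the unitary orbits by a universal multiple of $r$ [CiE].

**(F5)** Let $\ell_i,\ell_i'$ be countably many creation operators on a full Fock space, associated to orthonormal vectors. They are isometries with pairwise orthogonal ranges. Let $\mathcal S$ be the unital C\*-algebra generated by the free circular elements $c_i=\ell_i+\ell_i'^*$. By strong convergence of Gaussian matrices [HT2], $\mathcal S$ embeds unitally in $\prod_NM_N/\bigoplus_NM_N$.

## 2. Charts and a local-to-global principle

In Sections 2 and 3, $B$ is a separable unital nuclear C\*-algebra, and $C\subseteq B$ is a C\*-subalgebra containing $1_B$.

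Let $E$ be a C\*-algebra equipped with a unital \*-homomorphism $C\to E$, which we suppress from the notation. Scalar matrices are regarded as matrices over $E$. Let $\mathcal F\subset C$ be a finite set of self-adjoint contractions, and let $\varepsilon>0$.

An $(\mathcal F,\varepsilon)$-*chart* in $E$ consists of a ucp map $\psi:C\to M_k$, a positive contraction $b\in E$, and finitely many rows $x_j\in M_{1,k}(E)$ such that
$$\Big\|\sum_jx_j^*x_j-1_k\otimes b\Big\|<\varepsilon,\qquad \Big\|\sum_{a\in\mathcal F}\sum_j\delta_a(x_j)^*\delta_a(x_j)\Big\|<\varepsilon. \tag{2.1}$$
Here $\delta_a(x)=ax-x\psi(a)$. The *mass* and *defect* of the chart are the positive elements
$$R=\sum_jx_jx_j^*,\qquad D=\sum_jx_j(1-1_k\otimes b)x_j^*+\sum_{a\in\mathcal F}\sum_j\delta_a(x_j)\delta_a(x_j)^*$$
of $E$. Let $\Gamma(E)\subset E\oplus E$ be the convex cone generated by all these pairs $(R,D)$.

We say that $E$ is *covered over $C$* if, for every $(\mathcal F,\varepsilon)$, the pair $(1,0)$ is in the norm closure of $\Gamma(E)$. A von Neumann algebra is *weakly covered over $C$* if the same holds with the ultraweak closure.

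**Proposition 2.1.** *If $\pi(B)''$ is weakly covered over $C$ for every factor representation $\pi$ of $B$, then $B$ is covered over $C$.*

*Proof.* Fix $(\mathcal F,\varepsilon)$. We first show that $\Gamma(B)$ is ultraweakly dense in $\Gamma(B^{**})$.

Let $(\psi,b,(x_j))$ be a chart in $B^{**}$. By Kaplansky's theorem, there are bounded nets of rows $x_j^\alpha$ over $B$ and positive contractions $b^\alpha\in B$ converging \*-strongly to $x_j$ and $b$. The two expressions inside the norms in (2.1), formed from $x_j^\alpha$ and $b^\alpha$, give a net in $M_k(B)\oplus M_k(B)$. Its ultraweak limit has norm less than $\varepsilon$. By Hahn–Banach, every tail of this net has a convex combination of norm less than $\varepsilon$. If its coefficients are $t_\alpha$, then
$$\Big(\psi,\ \sum_\alpha t_\alpha b^\alpha,\ (t_\alpha^{1/2}x_j^\alpha)_{\alpha,j}\Big)$$
is a chart in $B$. Its mass and defect are convex combinations of the corresponding expressions in $x_j^\alpha$ and $b^{\alpha'}$, with both indices in the tail. They therefore converge ultraweakly to $R$ and $D$ as the tail shrinks. This proves density.

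Let $\Omega$ be the weak\* compact convex set of pairs $(f,g)$ of hermitian functionals on $B$ such that
$$\|f\|+\|g\|\le1,\qquad f(R)+g(D)\le0\quad\text{for all }(R,D)\in\Gamma(B).$$
By density, the last inequality also holds on $\Gamma(B^{**})$. Suppose that $(1,0)$ is not in the norm closure of $\Gamma(B)$. By Hahn–Banach and Krein–Milman, some extreme point $(f,g)$ of $\Omega$ has $f(1)>0$.

Let $z\in B^{**}$ be a central projection. Multiplying $b$ and the $x_j$ by $z$ turns a chart into a chart with mass $zR$ and defect $zD$. Hence $(f(z\,\cdot),g(z\,\cdot))\in\Omega$. Norms of functionals add over orthogonal central projections, so extremality forces the central support $z$ of $(f,g)$ to be a minimal central projection.

Thus $zB^{**}$ is a factor. Charts in $zB^{**}$ are charts in $B^{**}$, so the hypothesis gives $f(1)=f(z)\le0$. This is a contradiction. ∎

## 3. From charts to one order zero map

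**Lemma 3.1.** *Let $h=\operatorname{diag}(1/L,2/L,\dots,1)\in M_L$, and let $r$ be a positive contraction in a unital C\*-algebra. There is a unitary matrix $u$ over $C^*(1,r)$ with*
$$\big\|u\big(\operatorname{diag}(1_L,r)\otimes h\big)u^*-\operatorname{diag}(1_L,0)\otimes h\big\|<2/L.$$

*Proof.* A diagonal matrix of real continuous functions on a compact space is approximately unitarily equivalent to its pointwise decreasing rearrangement. For two functions $f_1,f_2$, conjugate by a rotation whose angle is $0$ where $f_1\ge f_2$ and $\pi/2$ where $f_1\le f_2-\kappa$, and let $\kappa\to0$. The general case follows by repeatedly sorting adjacent pairs.

At each point of the spectrum of $r$, both matrices in the statement have each of $1/L,\dots,1$ as an entry $L$ times, together with $L$ further entries. These further entries lie in $[0,1]$ for the first matrix and are zero for the second. Inserting them shifts the common sorted list by at most $L$ places. Hence the two decreasing rearrangements differ by at most $1/L$. ∎

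**Proposition 3.2.** *Suppose that $B$ is covered over $C$. Let $\mathcal F\subset C$ be a finite set of self-adjoint contractions, and let $L\in\mathbb N$. There are a finite-dimensional algebra $F$, a ucp map $\psi:C\to F$, a cpc order zero map $\varphi:F\to B\otimes M_N$ for some $N$, and a positive matrix $H\in M_N$ with eigenvalues $0,1/L,\dots,1$ of equal multiplicity, such that*
$$\|\varphi\psi(a)-a\otimes H\|<4/L\qquad(a\in\mathcal F).$$

*Proof.* **Step 1: assembling the charts.** Choose finite sets $\mathcal F\subseteq\mathcal F_1\subseteq\mathcal F_2\subseteq\cdots$ with dense union in the self-adjoint contractions of $C$. Fix $n$ for the moment. Using rational coefficients and repeating charts, we find an integer $m$ and finitely many $(\mathcal F_n,1/n)$-charts $(\psi_i,b_i,(x_{ij})_j)$ in $B$ with
$$\Big\|\frac1m\sum_iR_i-1\Big\|<\frac1n,\qquad\Big\|\frac1m\sum_iD_i\Big\|<\frac1n.$$
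Put $F=\bigoplus_iM_{k_i}\subseteq M_K$, $\psi=\bigoplus_i\psi_i$ and $b=\bigoplus_i1_{k_i}\otimes b_i\in M_K(B)$. Then $b$ commutes with $F$.

For each $i,j$ and each $l\le m$, form the $m\times K$ matrix with $m^{-1/2}x_{ij}$ in row $l$ and block $i$, and zeros elsewhere. Rename these matrices $x_j$. Let $a\in C$ act diagonally on the left. For $a\in\mathcal F_n$, each of the following has norm less than $1/n$:
$$\begin{gathered}\sum x_j^*x_j-b,\qquad\sum x_jx_j^*-1_m,\qquad\sum x_j(1-b)x_j^*,\\ \sum\delta_a(x_j)^*\delta_a(x_j),\qquad\sum\delta_a(x_j)\delta_a(x_j)^*.\end{gathered}\tag{3.1}$$

All these objects depend on $n$. Inside
$$\prod_nM_{m_n+K_n}(B\otimes\mathcal S)\Big/\bigoplus_nM_{m_n+K_n}(B\otimes\mathcal S),$$
let $\mathcal D$ be the relative commutant of the elements $\big((a\otimes1_{m_n})\oplus\psi_n(a)\big)_n$, for $a\in C$. It contains $P=(1_{m_n}\oplus0)_n$ and $b=(0\oplus b_n)_n$. Square brackets will denote Cuntz classes in matrices over $\mathcal D$.

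**Step 2: comparison.** Index the circular elements of (F5) by triples. For a finite family $z=(z_j)$ of rectangular matrices over $B$, let $G_{p,t}(z)$ be the $p\times t$ block matrix with $(\mu,\nu)$ entry $\sum_jz_j\otimes c_{j\mu\nu}$. Splitting $c=\ell+\ell'^*$ gives
$$G_{p,t}(z)=T+S^*,\qquad T^*T=p\sum_jz_j^*z_j\otimes1_t,\qquad S^*S=t\sum_jz_jz_j^*\otimes1_p. \tag{3.2}$$
Apply this to the families $(x_j)$ and $(\delta_a(x_j))$. By (3.1), for fixed $p,t$ the sequence $G_{p,t}(x)$ is bounded and defines a matrix over $P\mathcal D(1-P)$.

Put $s=3L$ and $t=s+1$, and choose $\theta$ with $t/(t+1)<\theta<1$. Choose continuous functions $g_0,g_1:[0,1]\to[0,1]$ such that $g_0=0$ on $[0,\theta]$, $g_1=1$ near $1$, and $g_0g_1=g_1$. Put $e=g_0(b)$.

First let $X=G_{t+1,t}(x)$. In coordinate $n$, and in a faithful representation, (3.1) and (3.2) give
$$\|X\xi\|\ge\Big(\sqrt{(t+1)(\theta-1/n)}-\sqrt{t(1+1/n)}\Big)\|\xi\|$$
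for large $n$ and all $\xi$ in the range of $e\otimes1_t$. The coefficient has a positive limit. So $(e\otimes1_t)X^*X(e\otimes1_t)$ dominates a positive multiple of $e^2\otimes1_t$, and
$$t[e]\le(s+2)[P].\tag{3.3}$$

Next let $Y=G_{s,t}\big((x_jg_1(b))_j\big)$, which is again a matrix over $\mathcal D$. The element $1-g_1(b)^2$ is at most a fixed multiple of $1-b$. So (3.1) gives $\|\sum_jx_jg_1(b)^2x_j^*-1_m\|\to0$. By (3.2),
$$\|Y^*\xi\|\ge\big(\sqrt t-\sqrt s-o(1)\big)\|\xi\|.$$
Thus $YY^*$ is invertible in $M_s(P\mathcal DP)$. The element $V=Y^*(YY^*)^{-1/2}$ satisfies
$$V^*V=P\otimes1_s,\qquad(e\otimes1_t)V=V.$$

**Step 3: absorbing the remainder.** The element $r=e\otimes1_t-VV^*$ is a positive contraction orthogonal to $VV^*$. By (3.3),
$$[r]+s[P]\le(s+2)[P].$$
Induction gives $i[r]+s[P]\le(s+2i)[P]$ for all $i$. In particular $s[r]\le3s[P]$.

Let $\eta>0$. There is then $w\in M_{3s,ts}(\mathcal D)$ with $w=(P\otimes1_{3s})w$ and $w^*w=(r-\eta)_+\otimes1_s$. Put
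$$y_0=\begin{pmatrix}V^*\otimes1_s\\ w\end{pmatrix}.$$
This is a contraction with $\|y_0^*y_0-e\otimes1_{ts}\|\le\eta$. Since $rV=0$ and $s^2=3sL$, we have
$$y_0y_0^*=\operatorname{diag}(1_L,ww^*)\in M_{L+1}\big(M_{3s}(P\mathcal DP)\big).$$
Take $h$ and $u$ from Lemma 3.1, applied to $ww^*$. Set
$$y=u(y_0\otimes h^{1/2}),\qquad d=e\otimes1_{ts}\otimes h,\qquad H_0=\operatorname{diag}(1_L,0)\otimes1_{3s}\otimes h.$$
The eigenvalues $0,1/L,\dots,1$ of the scalar matrix $H_0$ have equal multiplicity.

Since $y$ is a matrix over $P\mathcal D(1-P)$, we may lift it and pass to a large coordinate $n$. This gives a rectangular contraction $y$ over $B\otimes\mathcal S$ with
$$\|y^*y-d\|<2\eta,\qquad\|yy^*-1_m\otimes H_0\|<3/L,\qquad\|ay-y\psi(a)\|<\eta\quad(a\in\mathcal F).$$
Here $F=F_n$ acts by amplification, and $d=g_0(b_n)\otimes1_{ts}\otimes h$ commutes with $F$ exactly.

**Step 4: the order zero map.** Choose a continuous $g:[0,1]\to[0,1]$ that is $0$ on $[0,2\eta]$ and $1$ on $[3\eta,1]$. Put $z=yg(d)$ and $d'=(d-2\eta)g(d)^2$. Then
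$$0\le d'\le z^*z\le d'+4\eta,\qquad\|y-z\|^2\le5\eta.$$
Let $z=v|z|$ be the polar decomposition in the bidual. Since $d'$ lies in the hereditary subalgebra generated by $|z|$, the element $y'=vd'^{1/2}$ is a matrix over $B\otimes\mathcal S$. It satisfies $y'^*y'=d'$ and $\|y-y'\|\le5\sqrt\eta$.

As $d'$ commutes with $F$, the map $\varphi_0(f)=y'fy'^*$ is cpc order zero on $F$. If $\eta$ is small enough, then
$$\|\varphi_0\psi(a)-a\otimes1_m\otimes H_0\|\le3/L+\eta+10\sqrt\eta<4/L\qquad(a\in\mathcal F).$$

Finally, $B\otimes\mathcal S=B\otimes_{\max}\mathcal S$ because $B$ is nuclear. So (F5) gives a \*-homomorphism
$$B\otimes\mathcal S\to\prod_N(B\otimes M_N)\Big/\bigoplus_N(B\otimes M_N)$$
extending the constant embedding of $B$. Apply it entrywise to $\varphi_0$, lift the resulting order zero map by (F2), and take a large coordinate. ∎

**Corollary 3.3.** *Suppose that $B$ is covered over $C$. There are finite-dimensional algebras $F_n$, ucp maps $\psi_n:C\to F_n$, cpc order zero maps $\varphi_n:F_n\to B\otimes\mathcal Z$, and a Lebesgue sequence $(y_n)$ such that*
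$$\|\varphi_n\psi_n(a)-a\otimes y_n\|\to0\qquad(a\in C).$$

*Proof.* Apply Proposition 3.2 with $L=n$ and increasing finite sets. Compose with $\mathrm{id}_B\otimes\iota$, where $\iota:M_N\to\mathcal Z$ is cpc order zero and $\tau_{\mathcal Z}(\iota(1))>1-1/n$. Put $y_n=\iota(H)$. For every $p\ge1$,
$$\tau_{\mathcal Z}(y_n^p)=\tau_{\mathcal Z}(\iota(1)^p)\operatorname{tr}(H^p)\to1/(p+1).\qquad∎$$

## 4. Charts in a factor

In this section, $M$ is a factor with separable predual, and $C\subseteq M$ is a separable nuclear C\*-subalgebra containing $1_M$. Let $K(M)$ be the norm-closed ideal generated by the finite projections of $M$, and put $I=C\cap K(M)$.

**Proposition 4.1.** *The factor $M$ is weakly covered over $C$ in each of the following cases.*

(a) *$I=0$ and $C$ is quasidiagonal.*

(b) *$M$ has a faithful normal semifinite trace $\tau$, the ideal $I$ acts nondegenerately, and some quasidiagonal trace on $C$ agrees with $\tau$ on $I$.*

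Fix $(\mathcal F,\varepsilon)$. Put $\mathcal G=\{1\}\cup\mathcal F\cup\{a^2:a\in\mathcal F\}$ and $\eta=\varepsilon/(5|\mathcal G|)$.

### Recognizing and completing charts

Suppose that $\psi:C\to M_k$ is ucp, that $q\in M$ is a projection, and that rows $x_j=x_j(1_k\otimes q)$ satisfy
$$\|\psi(a^2)-\psi(a)^2\|<\eta\quad(a\in\mathcal F),\qquad\Big\|\sum_jx_j^*cx_j-\psi(c)\otimes q\Big\|<\eta\quad(c\in\mathcal G).\tag{4.1}$$
Expanding the product gives $\|\sum_j\delta_a(x_j)^*\delta_a(x_j)\|<5\eta$ for $a\in\mathcal F$. So $(\psi,q,(x_j))$ is a chart. In terms of the map $\beta(y)=\sum_jx_jyx_j^*$ on $M_k$, its mass and defect are
$$\Delta(\beta,\psi):=\Big(\beta(1),\ \sum_{a\in\mathcal F}\big(a\beta(1)a-a\beta(\psi(a))-\beta(\psi(a))a+\beta(\psi(a)^2)\big)\Big).$$
This expression is linear and norm continuous in $\beta$.

The next lemma says that maps vanishing on $I$ can be implemented with arbitrarily small mass.

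**Lemma 4.2.** *Let $\gamma:C\to M_k$ be cp with $\gamma(I)=0$, let $q\in M$ be a projection, and let $\kappa>0$. There are finitely many rows $v_j=v_j(1_k\otimes q)$ over $M$ with*
$$\Big\|\sum_jv_j^*cv_j-\gamma(c)\otimes q\Big\|<\kappa\quad(c\in\mathcal G),\qquad\Big\|\sum_jv_jv_j^*\Big\|<\kappa.$$

*Proof.* The set of maps $\gamma$ for which this holds for all $\kappa$ is a point-norm closed convex cone. Cp maps $C/I\to M_k$ correspond to positive functionals on $M_k(C/I)$. By Krein–Milman, it suffices to treat pure states. By Kadison transitivity, we may therefore assume that
$$\gamma(c)=[f(c_s^*cc_t)]_{s,t},$$
where $f$ is a pure state of $C$ vanishing on $I$ and $c_1,\dots,c_k\in C$.

By excision [AAP], there is a positive contraction $u\in C$ with $f(u)=1$ such that $\|u(x-f(x))u\|$ is as small as we wish for all $x=c_s^*cc_t$ with $c\in\mathcal G$. Put $p=\chi_{(1/2,1]}(u)\in M$. Then
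$$\|p(x-f(x))p\|\le4\|u(x-f(x))u\|.$$
The projection $p$ is infinite. Otherwise $(u-1/2)_+$ would lie in $I$, although $f$ takes the value $1/2$ on it.

So for every $r$ there are isometries $w_1,\dots,w_r\in M$ with orthogonal ranges under $p$. Take $v_j=r^{-1/2}(c_1w_jq,\dots,c_kw_jq)$. The first estimate follows from the choice of $u$. The second holds for large $r$, since $\sum_jv_jv_j^*\le r^{-1}\sum_sc_sc_s^*$. ∎

### Proof of Proposition 4.1(a)

There are ucp maps $\psi:C\to M_k$ and cpc maps $\beta:M_k\to C$ such that, on $\mathcal G$, the map $\psi$ is arbitrarily nearly multiplicative and $\beta\psi$ is arbitrarily close to the identity [BK]. To see this, start with a ucp approximation $\rho\sigma$ of the identity through a matrix algebra. Write $\sigma=v^*\pi(\cdot)v$ with $\pi$ unital, faithful and essential. By Voiculescu's theorem, $\pi$ is a quasidiagonal representation. Compress it by a finite-rank projection that almost commutes with $\pi(\mathcal G)$ and almost contains the range of $v$. This gives $\psi$, and we take $\beta=\rho(v^*\cdot v)$.

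The resulting pairs $\Delta(\beta,\psi)$ tend to $(1,0)$. It is therefore enough to show that $\Delta(\beta,\psi)$ is in the norm closure of $\Gamma(M)$ whenever $\psi$ satisfies the first condition of (4.1).

Factoring the Choi matrix, write $\beta(y)=\sum_jw_jyw_j^*$ with rows $w_j$. Let $\kappa>0$ be small. Apply Lemma 4.2 to $\gamma=\psi$ and $q=1$, with tolerance $\kappa^3$. The rows $\kappa w_j$ and $v_j$ together satisfy (4.1). After multiplication by $\kappa^{-2}$, the mass and defect of this chart tend to $\Delta(\beta,\psi)$ as $\kappa\to0$. ∎

### Nuclear approximations that respect the trace

Assume now the hypotheses of (b). Put $N=C''=I''$. Choose an approximate unit $(u_m)$ of $I$ with $u_{m+1}u_m=u_m$, and let
$$I_0=\{c\in I:\ u_mc=c=cu_m\text{ for some }m\}.$$
This is a dense \*-subalgebra of $I$. It is contained in the ideal $\mathfrak n\subseteq N$ of elements whose support has finite trace. In particular $\tau$ is semifinite on $N$.

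Call a cp map $\sigma:N\to M_d$ *regular* if
$$\sigma(c)=\Big[\sum_j\tau(x_{js}^*cx_{jt})\Big]_{s,t}\tag{4.2}$$
for finitely many rows $x_j=(x_{j1},\dots,x_{jd})$ over $\mathfrak n$. Regular maps are closed under direct sums, under composition with cp maps between matrix algebras, and under precomposition with $c\mapsto e^*ce$ for $e\in N$.

Their restrictions are point-norm dense in the cp maps $I\to M_d$. Indeed, they correspond to sums of vector functionals from a dense subspace of the faithful representation of $M_d(I)$ on $L^2(N,\tau)^d$.

Let $\mathcal C$ be the set of maps $\Phi=\rho\sigma$ with $\sigma$ regular, $\rho:M_d\to I_0$ cp, and $\tau\Phi\le\tau$ on $N_+$. Taking direct sums shows that $\mathcal C$ is convex.

For such a $\Phi$, put $d_{st}=\sum_jx_{jt}x_{js}^*$ and define
$$\Phi^\dagger(y)=\sum_{s,t}\tau(\rho(e_{st})y)\,d_{st}\qquad(y\in N).\tag{4.3}$$
Then $\tau(c\Phi^\dagger(y))=\tau(\Phi(c)y)$ for $c,y\in N$. Being the trace adjoint of a cp map, $\Phi^\dagger$ is cp. It is contractive because $\tau\Phi\le\tau$.

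**Lemma 4.3.** *There are $\Phi_i\in\mathcal C$ and cp maps $\Phi_i':C\to C$ vanishing on $I$ such that, for every $a\in C$,*
$$\Phi_i(a)+\Phi_i'(a)\to a\ \text{ in norm},\qquad\Phi_i^\dagger(a)\to a\ \text{ ultraweakly}.$$

*Proof.* We first show that $\mathrm{id}_I$ lies in the point-norm closure of $\mathcal C|_I$. By convexity, point-weak approximation suffices. Write $I^{**}=N\oplus N^\perp$, and let $z$ be the unit of $N$.

Let $p$ be the support of $u_m$ in $N$. The algebra $pNp$ is finite and injective, hence hyperfinite by Connes' theorem [Co]. Consider the maps $c\mapsto E(pcp)$, where $E$ is the trace-preserving expectation onto a finite-dimensional unital subalgebra of $pNp$. They approximate $\mathrm{id}_N$ point-ultraweakly and do not increase $\tau$. Written in matrix units, they have the form $\rho_1\sigma_1$ with $\sigma_1$ regular and $\rho_1$ a cp map into $N$.

By nuclearity of $I$ and density of the regular maps, we can also approximate $c\mapsto(1-z)c$ on $I$ by maps $\rho_2\sigma_2$, with $\sigma_2$ regular and $\rho_2$ a cp map into $N^\perp$.

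Taking direct sums, we obtain a regular $\sigma$ and a cp map $\rho:M_d\to I^{**}$ such that $\rho\sigma|_I$ lies in a prescribed point-ultraweak open neighbourhood of the inclusion, and $\tau(z\rho\sigma(\cdot))\le\tau$. Both properties persist for $u\rho(\cdot)u$, where $u=u_m$ and $m$ is large.

Kaplansky's theorem, applied to the Choi matrix, gives cp maps $\rho_\alpha:M_d\to I$ converging point-ultraweakly to $\rho$. The functional $y\mapsto\tau(zuyu)$ is bounded and normal on $I^{**}$. Hence
$$\tau(u\rho_\alpha(\cdot)u)\to\tau(zu\rho(\cdot)u)$$
in the finite-dimensional space $M_d^*$. By (4.2), $\operatorname{Tr}\circ\,\sigma$ is at most a constant multiple of $\tau$. It follows that
$$\tau(u\rho_\alpha\sigma(\cdot)u)\le(1+o(1))\tau\quad\text{on }N_+.$$
After multiplication by scalars tending to $1$, the maps $u\rho_\alpha\sigma(\cdot)u$ belong to $\mathcal C$. This proves the first assertion.

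Now let $(e_i)$ be an approximate unit of $I$ that is quasicentral in $C$. Let $\varsigma:C/I\to C$ be a cpc splitting, which exists by Choi–Effros. Set
$$\Phi_i'(a)=(1-e_i)^{1/2}\varsigma(a+I)(1-e_i)^{1/2},\qquad\Phi_i(c)=\Xi_i(e_i^{1/2}ce_i^{1/2}).$$
Here $\Xi_i\in\mathcal C$ approximates $\mathrm{id}_I$ closely on $e_i^{1/2}\mathcal H_ie_i^{1/2}$, for a finite set $\mathcal H_i\subset C$. Indexing by finite subsets of $C$ and tolerances gives a net with the required norm convergence. In particular $\Phi_i(c)\to c$ for $c\in I$.

Let $\Theta$ be a point-ultraweak cluster point of the cpc maps $\Phi_i^\dagger$. For $c,y\in I_0$,
$$\tau(c\Theta(y))=\lim_i\tau(\Phi_i(c)y)=\tau(cy).$$
Taking $c\in u_mIu_m$ gives $u_m(\Theta(y)-y)u_m=0$ for all $m$. So $\Theta$ fixes $I_0$, which therefore lies in its multiplicative domain. For $a\in C$ we get
$$u_m\Theta(a)u_m=\Theta(u_mau_m)=u_mau_m.$$
Since $u_m\to1$ strongly, $\Theta(a)=a$. ∎

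### Proof of Proposition 4.1(b)

Choose $\Psi:C\to\prod_\omega F_n$ with $\tau_\omega\Psi=\tau$ on $I$. Cutting down by projections that lift $\Psi(1)$, we may assume that $\Psi$ is unital. Perturb $\tau_n$ by at most $1/n$ in norm so that its weights are positive rationals, and embed $F_n$ in a matrix algebra. We may then assume that $F_n=M_{k_n}$ and $\tau_n=\lambda_n\operatorname{Tr}$ with $\lambda_n>0$. Lift $\Psi$ to ucp maps $\psi_n:C\to M_{k_n}$.

Fix $\Phi=\rho\sigma$ and $\Phi'$ from Lemma 4.3, with $\|\Phi(c)+\Phi'(c)-c\|<\eta/3$ for $c\in\mathcal G$. Choose $u=u_m$ acting as a unit on the range of $\rho$, and put
$$Q_n=\chi_{(1/2,1]}(\psi_n(u)),\qquad\rho_n=Q_n\psi_n(\rho(\cdot))Q_n.$$
Since $1-Q_n\le2(1-\psi_n(u))$, the maps $\rho_n$ lift $\Psi\rho$. Since $Q_n\le4(\psi_n(u)-1/4)_+$, we have $\lim_\omega\tau_n(Q_n)\le4\tau(u)<\infty$.

On sequences whose supports have bounded trace, $\tau_\omega$ is simply $\lim_\omega\tau_n$. Hence, whenever $y\in C$ and $(y_n)$ is a bounded lift of $\Psi(y)$,
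$$\lim_{n\to\omega}\tau_n(\rho_n(e_{st})y_n)=\tau(\rho(e_{st})y).\tag{4.4}$$

The map $\rho_n\sigma$ is regular. Let $x_j$ now denote rows implementing it as in (4.2), and put $\beta_n(y)=\lambda_n\sum_jx_jyx_j^*$ for $y\in M_{k_n}$. For $c\in N$ we have $\tau(c\beta_n(y))=\tau_n(\rho_n\sigma(c)y)$. Therefore
$$\beta_n(y)=\sum_{s,t}\tau_n(\rho_n(e_{st})y)\,d_{st},$$
where the $d_{st}$ are those of $\sigma$. By (4.3) and (4.4), the pairs $\Delta(\beta_n,\psi_n)$ converge in norm along $\omega$ to
$$\Big(\Phi^\dagger(1),\ \sum_{a\in\mathcal F}\big(a\Phi^\dagger(1)a-a\Phi^\dagger(a)-\Phi^\dagger(a)a+\Phi^\dagger(a^2)\big)\Big).$$
By Lemma 4.3, these limits tend ultraweakly to $(1,0)$ as $\Phi$ runs through the net. It remains to show that $\Delta(\beta_n,\psi_n)$ is in the norm closure of $\Gamma(M)$ for $\omega$-almost all $n$.

For $\omega$-almost all $n$, the map $\psi_n$ satisfies the first condition of (4.1), and
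$$\|\rho_n\sigma(c)+\psi_n\Phi'(c)-\psi_n(c)\|<\eta/3\qquad(c\in\mathcal G).$$
Fix such an $n$. Choose a nonzero finite projection $q\in M$ with $x_j=x_j(1\otimes q)$ for all $j$. Apply Dixmier's averaging theorem in the finite factor $qMq$ to the entries of the matrices $\sum_jx_j^*cx_j$, for $c\in\mathcal G$. It gives unitaries $w_1,\dots,w_r\in qMq$ such that the rows
$$x_{jl}'=(\tau(q)/r)^{1/2}\,x_j(1\otimes w_l)$$
satisfy
$$\Big\|\sum_{j,l}x_{jl}'^*\,c\,x_{jl}'-\rho_n\sigma(c)\otimes q\Big\|<\eta/3\qquad(c\in\mathcal G).$$
The $w_l$ commute with scalar matrices, so $\sum_{j,l}x_{jl}'yx_{jl}'^*=\lambda_n^{-1}\tau(q)\beta_n(y)$ for $y\in M_{k_n}$.

Adjoin the rows that Lemma 4.2 gives for $\gamma=\psi_n\Phi'$, with tolerance $\kappa<\eta/3$. The combined family satisfies (4.1). After multiplication by $\lambda_n/\tau(q)$, its mass and defect tend to $\Delta(\beta_n,\psi_n)$ as $\kappa\to0$. ∎

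## 5. Cones and the proof of Theorem A

**Proposition 5.1.** *Let $A$ be separable, unital and nuclear. Let $k\in\mathcal Z$ be a positive contraction with spectrum $[0,1]$ whose distribution $\mu$ has no atom at $0$. Then $B=A\otimes\mathcal Z$ is covered over*
$$C=\mathbb C1+A\otimes C^*(k)\cong(A\otimes C_0(0,1])^\sim.$$

*Proof.* By Proposition 2.1, it suffices to treat a factor representation of $B$. The factor $M$ that it generates has separable predual. Every ideal of $B$ has the form $J\otimes\mathcal Z$, and charts pull back along quotients of $C$. So, replacing $A$ by a quotient, we may assume that $B\subseteq M$.

Write $B\cap K(M)=J\otimes\mathcal Z$. If $J=0$, then Proposition 4.1(a) applies, because cones are quasidiagonal [V].

Suppose that $J\ne0$. Then $M$ is semifinite, with trace $\tau$, and $J$ acts nondegenerately because $M$ is a factor. If $a\in J_+$ has finite support in $M$, uniqueness of the trace on $\mathcal Z$ gives
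$$\tau(a\otimes y)=\tau(a)\tau_{\mathcal Z}(y)\qquad(y\in\mathcal Z).\tag{5.1}$$
As $\mu(\{0\})=0$, the kernel projection of $1\otimes k$ annihilates every such $a$, and so is zero. The ideal $I=C\cap K(M)$ equals $C$ if $J=A$, and equals $J\otimes C^*(k)$ otherwise. In both cases it acts nondegenerately. We construct the quasidiagonal trace required by Proposition 4.1(b).

Choose an approximate unit $(e_n)$ of $J$, quasicentral in $A$, whose support projections $p_n$ are finite in $M$. Take $e_n=1$ if $J=A$. Put $\theta_n(a)=e_n^{1/2}ae_n^{1/2}$. Since $p_nMp_n$ is hyperfinite, there are trace-preserving expectations $E_n$ onto finite-dimensional unital subalgebras $F_n\subseteq p_nMp_n$ with
$$\|E_n\theta_n(a)-\theta_n(a)\|_{2,\tau}\to0$$
for all $a$ in a countable dense subset of $A$. Also choose positive contractions $k_n\in M_n$ whose distributions tend to $\mu$.

Consider the norm ultraproducts
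$$\mathcal E=\prod\nolimits_\omega(F_n\otimes M_n)\subseteq\mathcal M=\prod\nolimits_\omega(M\otimes M_n).$$
Let $\tau_\omega$ be induced by the traces $\tau_n=\tau\otimes\operatorname{tr}_n$. By lower semicontinuity, $\mathcal N=\{x\in\mathcal M:\tau_\omega(x^*x)=0\}$ is a closed ideal. Define
$$\theta(a)=(\theta_n(a)\otimes k_n)_n\in\mathcal M,\qquad\theta'(a)=(E_n\theta_n(a)\otimes k_n)_n\in\mathcal E.$$
These cpc maps agree modulo $\mathcal N$, and $\theta$ has order zero by quasicentrality.

There is a positive contraction $f\in\mathcal E\cap\mathcal N$ that commutes with $\theta'(A)$ and acts as a unit on $C^*(\theta'(A))\cap\mathcal N$. Indeed, a quasicentral approximate unit of $\mathcal E\cap\mathcal N$ satisfies these requirements approximately. Membership of $f$ in $\mathcal N$ is expressed by the countably many conditions $\lim_\omega\tau_n((f_n-1/j)_+)=0$. So Kirchberg's $\varepsilon$-test [KR, Lemma 3.1] gives an exact solution.

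The map $(1-f)\theta':A\to\mathcal E$ is then cpc order zero, and it agrees with $\theta$ modulo $\mathcal N$. These two order zero maps induce \*-homomorphisms $\Psi:C\to\mathcal E$ and $\Theta:C\to\mathcal M$, both sending $1$ to $1_{\mathcal E}$. They agree modulo $\mathcal N$. Hence $\tau'=\tau_\omega\Theta=\tau_\omega\Psi$ is a quasidiagonal trace on $C$.

Let $a\in J_+$ have finite support, and let $g\in C_0(0,1]_+$. Then $\Theta(a\otimes g(k))=(a\otimes g(k_n))_n$. By (5.1),
$$\tau'(a\otimes g(k))=\tau(a)\int g\,d\mu=\tau(a\otimes g(k))<\infty.$$
Such tensors $u$ include an approximate unit of $J\otimes C^*(k)$. The bounded functionals $\tau'(u\cdot u)$ and $\tau(u\cdot u)$ agree on elementary tensors, hence on $J\otimes C^*(k)$. By lower semicontinuity, $\tau'=\tau$ on $J\otimes C^*(k)$. If $J=A$, both traces are bounded and they also agree at $1$. Thus $\tau'=\tau$ on $I$. ∎

**Proof of Theorem A.** Every finite subset of a nuclear C\*-algebra lies in a separable nuclear subalgebra, and $A\otimes\mathcal Z$ is an ideal of $\tilde A\otimes\mathcal Z$. So we may assume that $A$ is separable and unital.

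Let $h\in\mathcal Z$ be a positive contraction with Lebesgue distribution. For each $n$, apply Proposition 5.1 with $k=h^{1/n}$, then apply Corollary 3.3, and precompose with $a\mapsto a\otimes h^{1/n}$. A diagonal choice gives cpc maps $\psi_n:A\to F_n$, cpc order zero maps $\varphi_n:F_n\to A\otimes\mathcal Z\otimes\mathcal Z$, and a Lebesgue sequence $(y_n')$ with
$$\|\varphi_n\psi_n(a)-a\otimes h^{1/n}\otimes y_n'\|\to0\qquad(a\in A).$$
All moments of $h^{1/n}$ tend to $1$. So $y_n=h^{1/n}\otimes y_n'$ is a Lebesgue sequence in $\mathcal Z\otimes\mathcal Z\cong\mathcal Z$. With the unitaries $u_n$ of (F4),
$$\varphi_n\psi_n(a)+(1\otimes u_n)\varphi_n\psi_n(a)(1\otimes u_n)^*\to a\otimes1\qquad(a\in A).\tag{5.2}$$
This is a two-coloured approximation through $F_n\oplus F_n$. Hence the first factor embedding $A\to A\otimes\mathcal Z$ has nuclear dimension at most one. Apply this with $A\otimes\mathcal Z$ in place of $A$, and use (F1). ∎

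## 6. Decomposition rank

**Lemma 6.1.** *Every trace $\tau$ on a separable C\*-algebra $A$ of finite decomposition rank is quasidiagonal.*

*Proof.* We use the standard fact that $\tau((x-\kappa)_+)\le\tau(y)$ for positive $x,y$ with $\|x-y\|<\kappa$. Write $d_\tau$ for the dimension function of $\tau$.

Let $d=\operatorname{dr}A$. By [KW, Proposition 5.1], there are cpc approximations $\varphi_n\psi_n\to\mathrm{id}_A$ through finite-dimensional algebras $F_n$, such that $\varphi_n=\sum_{l=0}^d\varphi_n^{(l)}$ is a sum of order zero maps and $(\psi_n)$ is asymptotically multiplicative. Let $\Psi:A\to\prod_\omega F_n$ be the induced \*-homomorphism.

Enumerate the pairs $(a,\kappa)$, where $a$ runs through a countable dense subset of $A_+$ and $\kappa>0$ is rational. Choose continuous functions $0\le g_\kappa\le1$ that vanish on $[0,\kappa/2]$ and equal $1$ on $[\kappa,\infty)$. Choose $\eta_n\to0$ eventually exceeding each of the null sequences
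$$\|\varphi_n(g_\kappa(\psi_n(a)))-g_\kappa(a)\|.$$
Using order zero functional calculus, put $\varphi_n'=\sum_l(\varphi_n^{(l)}-\eta_n)_+$. Then $\tau_n=\tau\varphi_n'$ is a trace on $F_n$, possibly with infinite values.

For each listed pair, we claim that
$$\tau((a-\kappa)_+)\le\lim_{n\to\omega}\tau_n((\psi_n(a)-\kappa)_+)\le\tau((a-\kappa/4)_+).\tag{6.1}$$
The elements $x_n=\varphi_n'((\psi_n(a)-\kappa)_+)$ converge in norm to $(a-\kappa)_+$. The first inequality follows by lower semicontinuity.

For the second, assume that its right side is finite, so that $d_\tau(g_\kappa(a))<\infty$. Put $Q_n=\chi_{(\kappa,\infty)}(\psi_n(a))\le g_\kappa(\psi_n(a))$. By the choice of $\eta_n$, for large $n$ and all $l$,
$$(\varphi_n^{(l)}(Q_n)-\eta_n)_+\precsim g_\kappa(a).$$
Therefore $d_\tau(x_n)\le(d+1)d_\tau(g_\kappa(a))$. For any $\zeta>0$ and large $n$,
$$\tau(x_n)\le\tau((x_n-\zeta)_+)+\zeta d_\tau(x_n)\le\tau((a-\kappa)_+)+\zeta(d+1)d_\tau(g_\kappa(a)).$$
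This proves (6.1).

Replace the infinite weights of $\tau_n$ by finite ones. Choose them so large that, for each of the first $n$ pairs, a previously infinite value $\tau_n((\psi_n(a)-\kappa)_+)$ becomes at least $n$. Then (6.1) still holds.

Put $\tau'=\tau_\omega\Psi$. The middle term of (6.1) also lies between $\tau'((a-\kappa)_+)$ and $\tau'((a-\kappa/4)_+)$. Given $c\in A_+$ and a rational $\kappa>0$, choose a listed $a$ with $\|a-c\|<\kappa/4$. Then
$$\tau((c-2\kappa)_+)\le\tau((a-\kappa)_+)\le\tau'((a-\kappa/4)_+)\le\tau'(c).$$
The same holds with $\tau$ and $\tau'$ exchanged. Letting $\kappa\to0$ gives $\tau=\tau'$. ∎

**Proof of Theorem B.** The implication (1)⇒(2) is trivial.

(2)⇒(3). The algebra $D=\mathbb C1+A\otimes\mathcal Z\subseteq\tilde A\otimes\mathcal Z$ has finite decomposition rank. Let $\tau$ be a trace on a quotient $\tilde A/J$. By Lemma 6.1, the restriction of $\tau\otimes\tau_{\mathcal Z}$ to the image of $D$ in $(\tilde A/J)\otimes\mathcal Z$ is quasidiagonal. This image contains $(\tilde A/J)\otimes1$, so $\tau$ is quasidiagonal.

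(3)⇒(1). We may assume that $A$ is unital. Every quotient of $A$ is quasidiagonal. To see this, apply (3) to the trace that is infinite on all nonzero positive elements of the quotient. The corresponding map $\Psi$ is injective, and it has a cpc lift by nuclearity.

Let $\pi$ be a factor representation of $A$, and put $M=\pi(A)''$. The ideal $\pi(A)\cap K(M)$ is either zero or nondegenerate. In the first case Proposition 4.1(a) applies. In the second case Proposition 4.1(b) applies, by (3). By Proposition 2.1, $A$ is covered over itself.

Corollary 3.3 and (F4) now give (5.2) with unital maps $\psi_n$. Taking $a=1$ shows that the two-coloured maps $F_n\oplus F_n\to A\otimes\mathcal Z$ have norms tending to $1$. After rescaling,
$$\operatorname{dr}(A\to A\otimes\mathcal Z)\le1.\tag{6.2}$$

Tensor these approximations with two-coloured approximations of $\mathrm{id}_{\mathcal Z}$. By (F1), we get $\operatorname{dr}(A\otimes\mathcal Z)\le3$. By Lemma 6.1, the algebra $A\otimes\mathcal Z$ itself then satisfies (3). So (6.2) holds with $A\otimes\mathcal Z$ in place of $A$, and (F1) gives (1). ∎

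**Proof of Corollary C.** If $A_0$ is separable with finite decomposition rank, then $\operatorname{dr}(A_0\otimes\mathcal Z)<\infty$. Theorem B gives $\operatorname{dr}(A_0\otimes\mathcal Z)\le1$, and this bound passes to local approximations. Finitely generated subhomogeneous algebras have finite decomposition rank [NW], which covers the locally subhomogeneous case. Finally, $C(X)\otimes\mathcal Z$ has the non-AF quotient $\mathcal Z$, so neither of its dimensions is zero. ∎

**Example 6.2.** Quasidiagonality of all quotients and of all bounded traces on them does not imply $\operatorname{dr}(A\otimes\mathcal Z)<\infty$.

Let $J$ be the stable simple AF algebra with $K_0(J)=\mathbb Q^2$, with the strict order. Choose projections $p,q\in J$ with $[p]-[q]=(1,-1)$. By stability, there is a partial isometry $v$ in the multiplier algebra of $J$ with $1-v^*v=p$ and $1-vv^*=q$. Then $A=C^*(J,v)$ is a unital essential extension of $C(\mathbb T)$ by $J$.

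The range of the index map meets $K_0(J)_+$ only in $0$, so $A$ is quasidiagonal [Sp, BD]. Its proper quotients are commutative, and its bounded traces factor through $C(\mathbb T)$.

Let $\tau$ be the trace on $J$ given by the first coordinate of $K_0(J)$, extended by $\infty$ on $A_+\setminus J$. Then $\tau(p)-\tau(q)=1$. But ultraproducts of finite-dimensional algebras have cancellation of projections, so every \*-homomorphism from $A$ into one makes $p$ and $q$ equivalent. Hence $\tau$ is not quasidiagonal. By Theorems A and B,
$$\dim_{\rm nuc}(A\otimes\mathcal Z)=1,\qquad\operatorname{dr}(A\otimes\mathcal Z)=\infty.$$

## References

- [AAP] C. Akemann, J. Anderson, G. Pedersen, *Excising states of C\*-algebras*, Canad. J. Math. 38 (1986).
- [BBSTWW] J. Bosa, N. Brown, Y. Sato, A. Tikuisis, S. White, W. Winter, *Covering dimension of C\*-algebras and 2-coloured classification*, Mem. Amer. Math. Soc. 257 (2019).
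- [BCW] N. Brown, J. Carrión, S. White, *Decomposable approximations revisited*, Abel Symp. 12 (2016).
- [BD] N. Brown, M. Dadarlat, *Extensions of quasidiagonal C\*-algebras and K-theory*, Adv. Stud. Pure Math. 38 (2004).
- [BGSW] J. Bosa, J. Gabe, A. Sims, S. White, *The nuclear dimension of $\mathcal O_\infty$-stable C\*-algebras*, Adv. Math. 401 (2022).
- [BK] B. Blackadar, E. Kirchberg, *Generalized inductive limits of finite-dimensional C\*-algebras*, Math. Ann. 307 (1997).
- [BO] N. Brown, N. Ozawa, *C\*-algebras and finite-dimensional approximations*, Amer. Math. Soc., 2008.
- [CE] J. Castillejos, S. Evington, *Nuclear dimension of simple stably projectionless C\*-algebras*, Anal. PDE 13 (2020).
- [CETWW] J. Castillejos, S. Evington, A. Tikuisis, S. White, W. Winter, *Nuclear dimension of simple C\*-algebras*, Invent. Math. 224 (2021).
- [CiE] A. Ciuperca, G. Elliott, *A remark on invariants for C\*-algebras of stable rank one*, Int. Math. Res. Not. (2008).
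- [Co] A. Connes, *Classification of injective factors*, Ann. of Math. 104 (1976).
- [EFS] S. Evington, G. Faurot, C. Schafhauser, *The nuclear dimension of extensions and graph C\*-algebras*, arXiv:2611.03082.
- [EHSSTW] S. Evington, S. Hua, C. Schafhauser, A. Seth, A. Tikuisis, S. White, *Regular simple nuclear C\*-algebras*, arXiv:2610.09390.
- [ENST] G. Elliott, Z. Niu, L. Santiago, A. Tikuisis, *Decomposition rank of approximately subhomogeneous C\*-algebras*, Forum Math. 32 (2020).
- [ERS] G. Elliott, L. Robert, L. Santiago, *The cone of lower semicontinuous traces on a C\*-algebra*, Amer. J. Math. 133 (2011).
- [HKW] I. Hirshberg, E. Kirchberg, S. White, *Decomposable approximations of nuclear C\*-algebras*, Adv. Math. 230 (2012).
- [HT1] U. Haagerup, S. Thorbjørnsen, *Random matrices and K-theory for exact C\*-algebras*, Doc. Math. 4 (1999).
- [HT2] U. Haagerup, S. Thorbjørnsen, *A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group*, Ann. of Math. 162 (2005).
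- [KR] E. Kirchberg, M. Rørdam, *Central sequence C\*-algebras and tensorial absorption of the Jiang–Su algebra*, J. Reine Angew. Math. 695 (2014).
- [KW] E. Kirchberg, W. Winter, *Covering dimension and quasidiagonality*, Internat. J. Math. 15 (2004).
- [NW] P. W. Ng, W. Winter, *A note on subhomogeneous C\*-algebras*, C. R. Math. Acad. Sci. Soc. R. Can. 28 (2006).
- [R] M. Rørdam, *The stable and the real rank of $\mathcal Z$-absorbing C\*-algebras*, Internat. J. Math. 15 (2004).
- [RT] L. Robert, A. Tikuisis, *Nuclear dimension and $\mathcal Z$-stability of non-simple C\*-algebras*, Trans. Amer. Math. Soc. 369 (2017).
- [RW] M. Rørdam, W. Winter, *The Jiang–Su algebra revisited*, J. Reine Angew. Math. 642 (2010).
- [Sp] J. Spielberg, *Embedding C\*-algebra extensions into AF algebras*, J. Funct. Anal. 81 (1988).
- [STW] C. Schafhauser, A. Tikuisis, S. White, *Nuclear C\*-algebras: 99 problems*, arXiv:2506.10902.
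- [SWW] Y. Sato, S. White, W. Winter, *Nuclear dimension and $\mathcal Z$-stability*, Invent. Math. 202 (2015).
- [T] A. Tikuisis, *High-dimensional $\mathcal Z$-stable AH algebras*, arXiv preprint, 2014.
- [TW] A. Tikuisis, W. Winter, *Decomposition rank of $\mathcal Z$-stable C\*-algebras*, Anal. PDE 7 (2014).
- [V] D. Voiculescu, *A note on quasi-diagonal C\*-algebras and homotopy*, Duke Math. J. 62 (1991).
- [WZ1] W. Winter, J. Zacharias, *Completely positive maps of order zero*, Münster J. Math. 2 (2009).
- [WZ2] W. Winter, J. Zacharias, *The nuclear dimension of C\*-algebras*, Adv. Math. 224 (2010).
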